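# Non-rectifiable spheres in asymptotic cones of nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely generated nilpotent group with a word metric whose asymptotic cone has a unit sphere that is not Euclidean rectifiable. The Euclidean Hausdorff dimension of this sphere exceeds its topological dimension, and its rectifiable subsets can be made to carry an arbitrarily small part of the cone measure. At most points of the cone the distance from the identity is not differentiable, all minimizers are abnormal, and none of them is bang-bang. The proof solves the associated time-optimal control problem explicitly on a set of endpoints of positive measure.

## 1. Introduction

By a theorem of Pansu [Pa], large word balls in a finitely generated nilpotent group converge, after rescaling, to the unit ball of a Carnot group. The limit distance is sub-Finsler, and its norm is polyhedral.

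Breuillard and Le Donne [BL] conjectured that the spheres of such a distance are rectifiable in the Euclidean sense, and related this to the error term in the volume of word balls. The question is one of the motivations of Barilari, Boscain, Le Donne and Sigalotti [BBLS], who verify rectifiability for Heisenberg, Grushin and Martinet structures by bounding the number of arcs of minimizers. Le Donne and Nalon [LN] proved it for free Carnot groups of step two. In any Carnot group, Le Donne and Nicolussi Golo [LNG] showed that the sphere is a Lipschitz graph near each point reached by no abnormal minimizer.

We show that the conjecture is false, and that it remains false if a set of cone measure zero may be discarded. Below, $S$ is the unit sphere, $\mathfrak m$ is its cone measure, and $\mathcal H^s$ is Euclidean Hausdorff measure.

**Theorem 1.** *There is $\varepsilon>0$ with the following property. For every $N\ge1$ there is a finitely generated torsion-free nilpotent group with a word metric whose asymptotic cone $G$, of topological dimension $n$, satisfies*
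$$\mathfrak m(E)<1/N\qquad\text{for every Borel set }E\subset S\text{ with }\mathcal H^{n-1+\varepsilon}(E)=0 .$$
*In particular $S$ has Euclidean Hausdorff dimension at least $n-1+\varepsilon$, and it is not countably $(n-1)$-rectifiable.*

**Theorem 2.** *In the same group $G$, there is a dilation-invariant set, filling more than $1-1/N$ of the volume of the unit ball, at each point $g$ of which:*

1. *the distance from the identity is not approximately differentiable in the Euclidean sense;*
2. *every minimizer from the identity to $g$ is abnormal;*
3. *no such minimizer is a finite concatenation of arcs with constant control.*

Thus the minimizing Sard property fails for polyhedral sub-Finsler Carnot groups. Our groups have very large step, and $\varepsilon$ is small. The proof uses the vertices of the unit ball of the norm, and makes no claim about sub-Riemannian distances.

The proof has three parts. First we build a nilpotent control system that writes real numbers digit by digit. A trajectory that violates its rules by $\delta$ changes the output only by $O(\delta^2)$. Next we embed this system in a Carnot group, so that violations cost time and the digits carry a small price. The main difficulty is that the resulting abnormal minimizers must reach a set of positive measure in the whole group. We achieve this with additional generators, and by letting the abnormal covector vary with the endpoint. Finally we compute the distance on that set. It is an affine expression, with smooth coefficients, in a function whose graph has dimension larger than one.

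We mention some related work. Lokutsievskiy and Zelikin [LZ] found polyhedral structures with pairs of points joined only by a chattering minimizer. Fractal spheres occur for homogeneous distances that need not be geodesic [LNG], and intrinsically regular surfaces can be Euclidean unrectifiable [KS, MM]. The use of digit expansions to produce many critical values is due to Kupka [Ku]. Lerario, Rizzi and Tiberio [LRT] realized it in a smooth, non-analytic endpoint map; see also [WZ]. The example of [LRT] satisfies the minimizing Sard property. The function $\sigma$ below is of the kind used by Sawyer [Sa] for Besicovitch sets. Its role is that of Balogh's surfaces tangent to a contact distribution on a set of positive measure [Ba].

### 1.1. Definitions

Let $G$ be a Carnot group with dilations $\mathrm{dil}_r$, and let $\mathcal X$ be a finite spanning set of its first layer. A *control* is a function $u\in L^1([0,1],\mathbb R^{\mathcal X})$. Its trajectory solves $\dot\gamma=\sum u_XX(\gamma)$ from the identity, and its *cost* is $|u|=\sum\int|u_X|$. We call $\int|u_X|$ the *amount* for which $X$ is used.

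Let $d(g)$ be the least cost needed to reach $g$. This is the minimum time under the constraint $\sum|u_X|\le1$. It is also the sub-Finsler distance from the identity for the norm with unit ball $\operatorname{conv}(\pm\mathcal X)$. A trajectory is *abnormal* if its control is a critical point of the endpoint map. The cone measure $\mathfrak m(E)$ of $E\subset S=\{d=1\}$ is the proportion of the unit ball occupied by $\bigcup_{0<r\le1}\mathrm{dil}_rE$.

If $\mathcal X$ lies in a rational form of the Lie algebra, then $\exp\mathcal X$ generates a lattice [Ra, Chapter II]. By [Pa], the asymptotic cone of its word metric is $G$ with the above distance.

Given positive integer weights on the coordinates of a vector space, the monomial field $F\partial_y$ has *degree* $\deg F-\deg y$. The polynomial fields of negative degree form a finite-dimensional graded nilpotent Lie algebra. They define triangular control systems. Hence, for bounded costs and initial points, trajectories are bounded and depend in a Lipschitz way on the initial point and on $u\in L^1$.

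We write $A\lesssim A'$ for $A=O(A')$. Estimates involving $\delta$ are asserted for sufficiently small $\delta>0$.

## 2. Two functions of the digits

Put $B=2^{49}$. An integer $D\ge2$ will be fixed in Section 3. For $\lambda,p,\xi\in[0,1)$, let $p^{(l)}$ be the digits of $p$ in base $B^D$, and $\xi^{(l)}$ those of $\xi$ in base $B^{2D}$. We use terminating expansions when there is a choice. Set
$$\sigma(\lambda,p)=\sum_{l\ge1}\frac{\lfloor B^l\lambda\rfloor}{B^l}\,p^{(l)}B^{-lD},\qquad f(\xi)=\sum_{l\ge1}\xi^{(l)}B^{-l(2D-1)} .$$
Call $x\in(0,1)$ *$M$-typical* if $\operatorname{dist}(M^lx,\mathbb Z)\ge1/(10l^2)$ for all $l\ge1$. For each integer $M\geq 2$ these numbers form a set of positive measure. Put
$$\gamma=1+\frac3{4D},\qquad \varepsilon=\frac1{2D}.$$

**Lemma 3.** *The following hold, with constants depending only on $D$.*

1. *If $p$ is $B^D$-typical, then $|\sigma(\lambda,p')-\sigma(\lambda,p)-\lambda(p'-p)|\lesssim|p'-p|^\gamma$ for all $p'\in[0,1)$.*
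2. *If $\xi$ is $B^{2D}$-typical, then $|f(\xi')-f(\xi)|\lesssim|\xi'-\xi|^{1/\gamma}$ for all $\xi'\in[0,1)$.*
3. *If $E\subset\mathbb R^2$ and $\mathcal H^{1+\varepsilon}(E)=0$, then $\{\xi:(\xi,f(\xi))\in E\}$ is Lebesgue null.*

*Proof.* If $p$ and $p'$ first differ at digit $l$, then $|p-p'|\gtrsim l^{-2}B^{-lD}$, while the left side of (1) is $O(B^{-l(D+1)})$. Since $\gamma D<D+1$, (1) follows. The same argument gives (2), because $\gamma(2D-1)>2D$.

For (3), take $\xi$ uniformly distributed and divide each digit by $B^{2D-1}$, with remainder. The remainders contribute to $f(\xi)$ a uniform variable on $[0,1]$, independent of the quotients. So the law of $f(\xi)$ has density at most one.

On a digit interval of length $r=B^{-2Dl}$, the function $f$ is a translated copy of itself, scaled vertically by $B^lr$. Therefore $(\xi,f(\xi))$ lies in a given square of side $r$ with probability $O(rB^{-l})=O(r^{1+\varepsilon})$. This implies (3). ∎

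For $\lambda,p\in[0,1)^4$ and $\xi\in[0,1)$ define
$$Z(\lambda,p,\xi)=\Big(\xi-\sum_{i=1}^4\sigma(\lambda_i,p_i),\ p_1,\dots,p_4,\ 1\Big)\in\mathbb R^6 .$$

## 3. An auxiliary control system

We consider a system $\dot w=\sum u_jY_j(w)$ with $w(0)=0$. Seven of its coordinates, $z=(z_0,\dots,z_5)$ and $z_*$, are called *outputs*. It comes with polynomials $Q_j(w,\lambda)\geq 0$, where $\lambda\in\mathbb R^4$, and $R(w)\geq 0$.

A control is *$\delta$-admissible for $\lambda$* if $|u|+|\lambda|=O(1)$, $z_5(1)\ge1/2$, and
$$\sum_j\int\big(u_j^-+Q_j(w,\lambda)|u_j|\big)+R(w(1))=O(\delta).$$
Here $u_j^-$ is the negative part. The constants in the conclusions below depend on those in this definition.

**Proposition 4.** *One can choose $D$, rational polynomial fields $Y_j$ homogeneous of degree $-1$, and sums of squares of rational polynomials $Q_j,R$, with the following properties. The outputs have equal weights, and $Y_j,Q_j,R$ do not depend on them. Moreover:*

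1. *For $\lambda,p\in(0,1)^4$, $\xi\in(0,1)$ and $h\in(1,2)$, there is a nonnegative control of uniformly bounded cost with $Q_ju_j\equiv0$, $R(w(1))=0$, and final outputs $z=hZ(\lambda,p,\xi)$, $z_*=hf(\xi)$.*
2. *Suppose that the $\lambda_i$ are $B$-typical and $\lambda'=\lambda+O(\delta^{1/2})$. For every control that is $\delta$-admissible for $\lambda'$, there are $p',\xi'$ such that the final outputs satisfy*
$$z=z_5Z(\lambda,p',\xi')+O(\delta^2),\qquad z_*=z_5f(\xi')+O(\delta^2).$$
3. *For two controls that are $\delta$-admissible for the same $\lambda'$ and are at $L^1$-distance $O(\delta)$, the final ratios $z/z_5$ differ by $O(\delta^2)$.*

### 3.1. The vector fields

Put $m=24$, $\beta=2m+1$ and $q=4m+2$, so that $B=2^\beta$. The coordinates are:

- a *clock* $U,r_0,\dots,r_3$, a variable $e$, and slack variables, of weight $1$;
- $c,s$ and $x_\iota,y_\iota$, for $0\le\iota\le9$, of weight $\beta$;
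- *counters* $A_\iota$, of weight $q\beta$;
- the outputs, of weight $W\beta$, where $W>D+m$ is odd.

The indices of $r$ are read modulo $4$. We take $D$ divisible by $4$, with $D\ge4q(2m+3)$.

For $\nu\in\mathbb R^{10}$ with $\nu_0\neq0$, let $\Psi_0(\nu)$ be the output vector with components
$$z_0=\frac{\nu_5}{\nu_0^{2D}}-\sum_{i=1}^4\frac{\nu_i\nu_{5+i}}{\nu_0^{D+1}},\qquad z_i=\frac{\nu_{5+i}}{\nu_0^D}\ \ (1\le i\le4),\qquad z_5=0,\qquad z_*=\frac{\nu_5}{\nu_0^{2D-1}} .$$
Write each term as a monomial of degree between $1$ and $3$ times $\nu_0^{-2j}$, with $D/2\le j\le D$. In the identity
$$\nu_0^{-2j}=(s/c)^j(1-X)^{-j},\qquad X=1-s\nu_0^2/c,$$
replace $(1-X)^{-j}$ by its Taylor polynomial of order $m$. Then substitute $\nu=A/s^q$ and multiply by $c^W$. The result is a polynomial vector $\Psi(c,s,A)$, homogeneous of degree $W\beta$. It is divisible by $s^{D/4}$ and vanishes for $A=0$.

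Let $\varphi$ be the polynomial with $\varphi(0)=0$, $\varphi(1)=1$ and $\varphi'(x)$ proportional to $x^m(1-x)^m$. Set
$$\pi_i=(r_ir_{i+1})^m,\qquad \Xi_\iota=\partial_{x_\iota}+s^{q-1}\varphi(y_\iota/s)\varphi'(x_\iota/s)\,\partial_{A_\iota}.$$
The fields $Y_j$ are the coordinate fields of $e$ and of the slack variables, with both signs, together with
$$\partial_U+\tfrac12\partial_{r_0},\qquad C_i=\partial_{r_{i+1}}-\partial_{r_i}\ \ (i=0,1,2),\qquad C_3=\tfrac12\partial_{r_0}-\partial_{r_3},$$
$$\pm e^{2m}(\partial_c+Wc^{W-1}\partial_{z_5}),\qquad \pm\pi_0\partial_s,$$
$$\pm\pi_1\big(\Xi_\iota+(\Xi_\iota\Psi)\cdot\partial_{(z,z_*)}\big),\qquad\pm\pi_1\partial_{y_\iota},\qquad\pm\pi_3\Xi_\iota,\qquad\pm\pi_3\partial_{y_\iota}.$$
They are polynomial of degree $-1$, and $z_5=c^W$ along every trajectory.

Put $\bar r=r_2+r_3$, $M_0=B^{2D}$ and $M_1=\dots=M_4=B^D$. Consider the following *constraints*, where each $\square$ is the square of a separate slack variable.

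- **(C1)** $eU$, $\ r_i-\square$, $\ x_\iota y_\iota(x_\iota-s)(y_\iota-s)$.
- **(C2)** $r_0r_1F$, for $F=x_\iota,\ y_\iota,\ A_\iota$.
- **(C3)** $r_2r_3F$, for $F=x_\iota,\ y_\iota,\ s-c\bar r^{2\beta},\ \bar r^\beta A_0-s^q$.
- **(C4)** $r_2r_3F-\square$, for $F=\lambda_is^q-\bar r^\beta A_i$ and $\bar r^\beta(A_i+s^q)-\lambda_is^q$ with $1\le i\le4$, and for $F=A_{5+i}$ and $(M_i-1)s^q-A_{5+i}$ with $0\le i\le4$.

Let $Q$ be the sum of their squares. We set $Q_j=Q+(1-U)^2+r_{i+2}^2+r_{i+3}^2$ when $Y_j=C_i$, and $Q_j=Q$ otherwise. Finally, $R=(1-U)^2+\sum r_i^2$.

### 3.2. Exact trajectories

*Proof of Proposition 4(1).* Move $e$ to $1$, move $c$ to $h^{1/W}$, and return $e$ to $0$. Raise $U$ to $1$, so that $r_0=1/2$.

Now apply $C_0,C_1,C_2,C_3$ cyclically, each $C_i$ until $r_i=0$. We call these motions the *steps* $0,1,2,3$ of *level* $l=1,2,\dots$. Level $l$ starts with $r_0=2^{-l}$. In the middle of step $i$ we have $\pi_i\gtrsim2^{-2ml}$. There we pause the clock and act as follows.

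- In step 0, move $s$ to $cB^{-2l}$.
- In step 1, let $(x_\iota,y_\iota)$ run $\nu_\iota$ times around the boundary of $[0,s]^2$, so that $A_\iota=\nu_\iota s^q$. Here $\nu_0=B^l$, $\nu_5=\xi^{(l)}$, and $\nu_i=\lfloor B^l\lambda_i\rfloor$, $\nu_{5+i}=p_i^{(l)}$ for $1\le i\le4$.
- In step 3, undo these loops with the fields containing $\pi_3$.

The slack variables are moved so that all constraints vanish. Level $l$ adds exactly $c^W\Psi_0(\nu)$ to the outputs. Its pauses cost $O(2^{2ml}B^{-l})=O(2^{-l})$, and the clock and slack variables cost $O(2^{-l/2})$. Summing over $l$ proves the claim. ∎

### 3.3. Approximate trajectories

*Proof of Proposition 4(2) and (3).* Since $Q$ vanishes initially and $|\frac d{dt}Q^2|\lesssim Q\sum|u_j|$, every constraint is $O(\delta^{1/4})$ at all times.

Write $O_l(\cdot)$ for a bound with an additional factor $C^l$, where $C$ depends only on $m$. We follow the levels $l\le l_*=\lfloor\kappa\log_2(1/\delta)\rfloor$. Here $\kappa>0$ is so small that each of the finitely many such factors below is at most $\delta^{-1/8}$. Thus $\kappa$ does not depend on $D$, and we also require $D\ge8/\kappa$.

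*The clock.* Start level 1 when $U$ first equals $1-\delta^{1/4}$. Before this time the $C_i$ are used for an amount $O(\delta^{1/2})$. Afterwards $U$ has variation $O(\delta^{1/4})$ and $e=O(\delta^{1/4})$. So $c$ is then constant up to $O(\delta^3)$, and its final value is at least $1/2$.

Suppose that step $i$ starts with $r$ within $\Delta$ of its exact value. End the step when $r_i$ first equals $\delta^{1/4}$. This time exists because $R(w(1))=O(\delta)$. During the step, $C_{i+1}$ and $C_{i+2}$ are used for an amount $O(\delta^{1/2})$, since their polynomials $Q_j$ contain $r_i^2$. The field $C_{i-1}$ is used for an amount at most $\Delta+O(\delta^{1/4})$, since $r_{i-1}\ge-O(\delta^{1/4})$.

Hence $r$ follows the exact step with error at most $10\Delta+O(\delta^{1/4})$. By induction the error at level $l$ is $O_l(\delta^{1/4})$. In particular,
$$\pi_j=O_l(\delta^3)\quad\text{during step }i\ne j.$$
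So, up to $O_l(\delta^3)$, the variable $s$ moves only in step 0, and $x,y,A$ move only in steps 1 and 3.

Apply (C2) and (C3) in the middle of steps 0 and 2. We find that $x,y=O_l(\delta^{1/4})$ during these steps, and that the value $s_l$ of $s$ in the middle of step 2 is $cB^{-2l}+O_l(\delta^{1/4})$.

*The counters.* During step 1 or 3, the curve $(X,Y)=(x_\iota,y_\iota)/s_l$ has length $O_l(1)$. By (C1) it stays within $\rho=O_l(\delta^{1/8})$ of the four lines $X=0,1$ and $Y=0,1$. Its endpoints are within $\rho$ of the origin.

Modify $\varphi$ by $O(\rho^m)$ in $C^1$ to a function $\tilde\varphi$ equal to $0$ and $1$ on the $\rho$-neighbourhoods of $0$ and $1$. Then $(\tilde\varphi(X),\tilde\varphi(Y))$ is a closed curve contained in the four lines, so $\int\tilde\varphi(Y)\,d\tilde\varphi(X)$ is an integer. Consequently the increment of $A_\iota$ over the step lies in $s_l^q\mathbb Z+O_l(\delta^3)$.

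By (C2), the integers of steps 1 and 3 cancel. Adding the errors of the previous levels, we get $A=O_l(\delta^3)$ in step 0, and
$$A=s_l^q\nu^l+O_l(\delta^3),\qquad \nu^l\in\mathbb Z^{10},$$
in step 2. Now (C3) and (C4) give
$$\nu_0^l=B^l,\qquad0\le\nu^l_{5+i}<M_i,\qquad \nu_i^l-O(\delta^{1/8})\le B^l\lambda_i'\le\nu_i^l+1+O(\delta^{1/8}).\tag{1}$$

*The outputs.* Their increment over level $l$ is the increment of $\Psi$ over step 1, up to $O_l(\delta^3)$. Since $1-s_l(\nu_0^l)^2/c=O_l(\delta^{1/4})$, Taylor's formula shows that it equals $c^W\Psi_0(\nu^l)+O_l(\delta^3)$.

After level $l_*$, the sum $\sum r_i$ can increase only by $O(\delta^{1/4})$, and $r_i\ge-O(\delta^{1/4})$. Hence $r$, and then $s$, remain $O(\delta^\kappa)$. As $\Psi$ is divisible by $s^{D/4}$, the outputs change only by $O(\delta^2)$. So the final outputs other than $z_5$ are those of
$$z_5\sum_{l\le l_*}\Psi_0(\nu^l)+O(\delta^2).$$

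Under the hypotheses of part (2), typicality and the last inequalities in (1) force $\nu_i^l=\lfloor B^l\lambda_i\rfloor$ for $l\le l_*$. This proves part (2).

In part (3) the two trajectories are $O(\delta)$-close, so the same subdivision into steps serves for both. The integers $\nu^l$ are those nearest to $A/s^q$ in step 2, and therefore agree. ∎

## 4. The sub-Finsler structure

### 4.1. The generators

Multiply the weights of $w$ by $9$, and denote the new weight of the outputs by $k_1+1$. Add coordinates $b_1,\dots,b_4$ of weight $1$, coordinates $v_0,\dots,v_6$ of weight $9$, and a coordinate $J$ of weight $k+1$. Here $k$ is a large even integer, and $k'=k-k_1-1\geq 2$.

Let $\mathfrak a$ be the Lie algebra of fields of negative degree that have no $b$-component, do not depend on $J$, and depend on $v$ only in their $J$-component. Let $\mathfrak a'$ be its part of degree at most $-2$. We work in the graded Lie algebra
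$$\mathbb RT\oplus\big(\operatorname{span}(\partial_{b_i})\ltimes\mathfrak a\big),$$
where $T$ is central of degree $-1$ and acts as the zero field.

Put $\omega=b_1+\dots+b_4$. For a list of homogeneous polynomials, $\langle F_1,F_2,\dots\rangle$ denotes $\sum F_i^2\omega^{n_i}$. The exponents are chosen so that the generator in which the expression occurs has degree $-1$. They are positive for large $k$. Within such a list we use two abbreviations.

- A rational point $P\in\mathbb R^4$ stands for three rational linear forms in $b$ defining the line $\mathbb RP$.
- The symbol $Q_j$, or $R$, stands for the polynomials of which it is the sum of squares, after substituting $\lambda_i=1-v_i^2$ and homogenizing with $v_0$.

Set $P_\rho=(\rho,1,0,0)$, $P'_\rho=(0,0,1,\rho)$ and $P_*=(0,2,1,0)$. Fix a set $\mathcal R$ of $k+1$ rationals in $[7,8]$. Let $I_r$ be the part of degree $r$ of the ideal $(b_1b_3,b_1b_4,b_2b_4)\subset\mathbb R[b]$.

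The set $\mathcal X$ consists of the following elements.

**(G1)** Four fields that move $b$:
$$\begin{aligned}
X_1&=T-\partial_{b_1},\\
X_3&=T+\partial_{b_3}+\big(b_1b_2^{k-1}-b_2^k+\langle v_0-b_2^9\rangle\big)\partial_J,\\
X_2&=T-\partial_{b_2}+\Big(\big\langle R,\ v_0^2z_0+\textstyle\sum_{i=1}^5(v_0^2-v_i^2)z_i\big\rangle+\eta'(k'+1)b_2^{k'}z_*\Big)\partial_J,\\
X_4&=T+\partial_{b_4}+b_2\omega^{k-1}\partial_J .
\end{aligned}$$

**(G2)** $T+b_1^8\big(\pm\partial_{v_i}+\langle P_5\rangle\partial_J\big)$, for $0\le i\le6$.

**(G3)** $T+(b_2b_3)^4\big(Y_j+\langle P_*,Q_j\rangle\partial_J\big)$.

**(G4)** $T\pm\eta Y+\Gamma\partial_J$, for the following pairs $(Y,\Gamma)$, with $\rho\in\mathcal R$.

- **(a)** $\Gamma=\langle P_\rho\rangle$, and $Y\in\mathfrak a$ is a monomial field of degree $-1$ divisible by $b_1$ and by some coordinate of $(w,v)$.
- **(b)** $\Gamma=\langle P'_\rho\rangle$, and $Y=\psi(b)\partial_y$ is a monomial field of degree $-1$ divisible by $b_4$. Here $y$ is a coordinate of $(w,v)$ other than $z_0,\dots,z_5$.
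- **(c)** $\Gamma=\langle P\rangle$ with $P=P_\rho$ or $P'_\rho$. Either $Y=\psi\partial_J$, with $\psi$ a monomial of $I_k$, or $Y=\psi\partial_{z_i}$, with $0\le i\le5$ and $\psi$ in a rational basis of $\{\psi\in I_{k_1}:d\psi(P)=0\}$.
- **(d)** For $1\le i\le5$, with $j=3,4$ in the first line and $j=1,2$ in the second:
$$Y=b_1^{k_1-2}b_j\big(b_2\partial_{z_i}-(b_1-2b_2)\partial_{z_0}\big),\quad\Gamma=\langle b_3,b_4,(b_1-3b_2)v_0^2+b_2v_i^2,\ v_0-b_2^9\rangle,$$
$$Y=b_4^{k_1-2}b_j\big(b_3\partial_{z_i}-(b_4-2b_3)\partial_{z_0}\big),\quad\Gamma=\langle b_1,b_2,(b_4-3b_3)v_0^2+b_3v_i^2,\ v_0v_6-b_3^{18}\rangle .$$

**(G5)** $X_*=T+Kb_1^k\partial_J$.

The rational numbers $\eta,\eta'\in(0,1]$ and $K>0$ will be chosen in this order. All elements of $\mathcal X$ are rational and of degree $-1$. So they generate a stratified Lie algebra $\mathfrak g$, and its group $G$ is the asymptotic cone of a word metric. The group $G$ acts on the right on the space of $(b,w,v,J)$ through the flows of these fields.

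If $u$ reaches $g$, then $a_i=\int u_{X_i}$ and $\tau=\sum_X\int u_X$ are linear functions of $\log g$. Let
$$\Omega=\{g:\ a_2=1,\quad a_1\in(9,10),\quad a_3\in(1,2),\quad a_4/a_3\in(9,10)\}.$$
This is an open subset of a hyperplane transverse to the dilations.

For $g\in\Omega$ we start trajectories at $b=o:=(a_1,1,0,0)$, with $w,v,J$ equal to zero. Let $\zeta(g)$ be the final value of $z$, and $\mathcal J(g)$ the final value of $J+a_3$. Starting from $b=o+\alpha$ instead defines $\zeta(g,\alpha)$. We write $\partial_j\zeta(g)$ for its derivatives at $\alpha=0$. These are all polynomial functions of $g$.

The intended path of $b$ is the *staircase*
$$(a_1,1,0,0)\to(0,1,0,0)\to(0,1,a_3,0)\to(0,0,a_3,0)\to(0,0,a_3,a_4).$$
Each line $\mathbb RP$ used above meets it exactly once.

### 4.2. Trajectories with small defect

For $X\ne X_*$, let the *penalty* $\Gamma_X$ be the $J$-component of $X$ at $\eta=\eta'=0$, increased by $1$ if $X=X_3$. With sums over $X\ne X_*$, define
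$$\mathrm{neg}(u)=\sum\int u_X^-,\qquad \mathrm{def}(u)=\mathrm{neg}(u)+\sum\int|\Gamma_X||u_X| .$$
Then
$$\mathcal J(g)=\sum\int\Gamma_Xu_X+\eta F_1+\eta'F_2+K\int b_1^ku_{X_*},\tag{2}$$
where $F_1$ collects the $J$-components of the fields $\pm Y$ in (G4), and $F_2=\int(k'+1)b_2^{k'}z_*u_{X_2}$.

Fix a bound $L$ on the cost. The coordinates $(b,w,v)$ are then bounded, independently of $\eta,\eta',K$. Each $b_i$ is monotone up to $\mathrm{neg}(u)$, so $b_i\ge-\mathrm{neg}(u)$ and $b_2\le1+\mathrm{neg}(u)$. Thus every summand of every penalty is at least $-O(\mathrm{neg}(u))$, where $1-b_2^k$ counts as one summand. In particular,
$$\sum\int\Gamma_Xu_X\ge\mathrm{def}(u)-C_1\mathrm{neg}(u).\tag{3}$$

Let $\Delta^\alpha\in\mathbb R^6$ be the total displacement of $z$ caused by the fields (d), for the trajectory starting at $o+\alpha$.

**Lemma 5.** *Suppose that $u$ reaches $g\in\Omega$, with $|u|\le L$, $\zeta_5(g)\ge1$ and $\mathrm{def}(u)\le\delta$. Then there are a covector $\lambda'=(1,\lambda_1',\dots,\lambda_5')$ and a control of the auxiliary system, $\delta$-admissible for $(\lambda_1',\dots,\lambda_4')$, whose final outputs $\bar z,\bar z_*$ satisfy:*

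1. *$\zeta-\bar z=O(\delta)$ and $\lambda'\cdot(\zeta-\bar z)=O(\delta^{3/2})$;*
2. *$F_1=O(\delta)$ and $F_2=\bar z_*+O(\delta)$;*
3. *$\zeta(g,\alpha)-\Delta^\alpha\in\mathbb R\bar z+O(\delta^{3/2})$ for $|\alpha|\le\delta$;*
4. *$\lambda'\cdot\zeta$ and all $\lambda'\cdot\partial_j\zeta$ are $O(\delta^{1/2})$.*

*The constants, and the required smallness of $\delta$, do not depend on $\eta,\eta',K$.*

*Proof.* **Step 1: the staircase.** The penalty of $X_3$ gives $\int(|b_1|+|1-b_2|)|u_{X_3}|=O(\delta)$. By approximate monotonicity, at all times
$$b_1b_3=O(\delta),\qquad(1-b_2)(a_3-b_3)=O(\delta).$$
Hence $b_2+b_3$ and $\omega$ are at least $1/2$. The penalty of $X_4$ now gives $b_2b_4=O(\delta)$, and so also $b_1b_4=O(\delta)$. Thus $b$ stays within $O(\delta^{1/2})$ of the staircase, and each fixed element of $I_r$ is $O(\delta)$ along the trajectory.

Let $t_1<\dots<t_5$ be the first times at which, respectively,
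$$b_1=6,\qquad b_1=4,\qquad b_3=3/4,\qquad b_4=b_2,\qquad b_4=4a_3 .$$
Put $\bar u_j=(b_2b_3)^4u_X$, where $X$ is the generator (G3) containing $Y_j$. The penalties imply that the following are $O(\delta)$:

- the amount of (a) after $t_1$, and of (b) before $t_5$;
- the variation of $v$ caused by (G2) outside $[t_1,t_2]$;
- the integral of $|\bar u_j|$ after $t_3$.

The fields (a) have no $v$-component, because of the weights. Hence $v=O(\delta)$ before $t_1$, and $v=v'+O(\delta)$ on $[t_2,t_5]$, where $v'=v(t_2)$. The penalty of $X_3$ gives $v_0'=1+O(\delta^{1/2})$. Define $\lambda_i'=1-(v_i')^2$ for $1\le i\le5$.

**Step 2: the fields (G4).** For each of them, Cauchy–Schwarz gives $\int\sqrt\Gamma\,|u_X|=O(\delta^{1/2})$.

Consider a field $\psi\partial_{z_i}$ of type (c) with $P=P_\rho$. We can write $\psi=b_3\psi_3+b_4\psi_4$, with $\psi_3,\psi_4$ vanishing on $\mathbb RP$. Where $\Gamma$ is small, $b_1\gtrsim1$ and so $b_3,b_4=O(\delta)$. Elsewhere we use $\psi=O(\delta)$. In both cases $|\psi|\lesssim\delta\sqrt\Gamma$. The case $P=P'_\rho$ is symmetric. So (c) contributes $O(\delta^{3/2})$ to the variation of $w$.

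Every field $Y$ of type (d) is $O(\delta)$ along the trajectory. Suppose its penalty is below a small constant. In the first family this forces $b_3,b_4\approx0$, $v_0\approx1$ and $b_1<7/2$. In the second it forces $b_1,b_2\approx0$, $|v_0|\gtrsim1$ and $b_4<7a_3/2$. In both cases the time lies in $[t_2,t_5]$, where $v=v'+O(\delta)$. The third entry of $\Gamma$ then yields
$$|\lambda'\cdot Y|\lesssim\delta\big(\sqrt\Gamma+\delta^{1/2}\big).$$
This bound is trivial when $\Gamma$ is not small. Consequently (d) contributes $O(\delta)$ to the variation of $z$, and $\lambda'\cdot\Delta^0=O(\delta^{3/2})$. We also see that (d) is used for an amount $O(\delta)$ before $t_1$.

The $w$-components of the fields (a) are $O(|b_1||w|)$. All other $w$-components lie in the ideal $(b_3,b_4)$. Gronwall's lemma gives $|w|\lesssim|b_3|+|b_4|+\delta$, and hence $b_1w=O(\delta)$. So (a) contributes $O(\delta^2)$ after $t_1$.

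Before $t_1$ we have $b_3,b_4=O(\delta)$. There (G3), (b), (c) and (d) together contribute $O(\delta^{3/2})$, and Gronwall's lemma gives $w=O(\delta^{3/2})$. Altogether (a) contributes $O(\delta^{3/2})$ to the variation of $w$.

The $J$-components of the fields $Y$ of type (c) are always $O(\delta)$. Those of type (a) are $O(|w|+|v|)=O(\delta)$ before $t_1$, and are used for an amount $O(\delta)$ afterwards. This proves $F_1=O(\delta)$.

Finally, before $t_4$ we have $b_4=O(\delta^{1/2})$, so (b) contributes $O(\delta^{3/2})$ there. It has no $z$-component.

**Step 3: the auxiliary system.** Let $\bar w$ solve the auxiliary system on $[0,t_4]$ with control $\bar u$. The $Y_j$ do not depend on $z$. By Step 2 and Gronwall's lemma, $w-\bar w$ therefore equals the displacement caused so far by (d), up to $O(\delta^{3/2})$. After $t_4$ we have $b_2=O(\delta^{1/2})$, so (G3) contributes $O(\delta^2)$. Thus
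$$\zeta=\bar z+\Delta^0+O(\delta^{3/2}),\tag{4}$$
which proves (1) and $\bar z_5\ge1/2$.

Before $t_2$ we have $\int|\bar u_j|=O(\delta^4)$. On $[t_2,t_4]$, each polynomial occurring in $Q_j(\bar w,\lambda')$ differs by $O(\delta^{1/2})$ from its homogenized version at $(w,v)$. Hence $\int Q_j(\bar w,\lambda')|\bar u_j|=O(\delta)$.

On $[t_3,t_4]$ we have $w=\bar w(t_4)+O(\delta)$, while $b_2$ passes from $1+O(\delta)$ to $O(\delta^{1/2})$. The penalty of $X_2$ gives
$$R(\bar w(t_4))=O(\delta),\qquad\lambda'\cdot\bar z=O(\delta^{1/2}).\tag{5}$$
So $\bar u$ is $\delta$-admissible. The interval $[t_3,t_4]$ contributes $\bar z_*+O(\delta)$ to $F_2$. The remaining times contribute $O(\delta)$, since $k'\ge2$. This proves (2).

**Step 4: shifting the initial point.** For $|\alpha|\le\delta$, the trajectory from $o+\alpha$ with the same control is $O(\delta)$-close to the original one in $(b,w,v)$. The estimates of Steps 2 and 3 remain valid, with the same times and the same $\lambda'$. They give
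$$\zeta(g,\alpha)=\bar z^\alpha+\Delta^\alpha+O(\delta^{3/2}),\qquad\lambda'\cdot\Delta^\alpha=O(\delta^{3/2}).$$
The new auxiliary control is at distance $O(\delta)$ from $\bar u$. By Proposition 4(3), $\bar z^\alpha=\chi\bar z+O(\delta^2)$ for a scalar $\chi=1+O(\delta)$. This proves (3).

With (4) and (5) we obtain $\lambda'\cdot(\zeta(g,\alpha)-\zeta(g))=O(\delta^{3/2})$. The second derivatives in $\alpha$ are bounded, so taking $|\alpha|=\delta$ proves the last assertion of the lemma. ∎

## 5. Optimal trajectories

### 5.1. A family of trajectories

Fix the following *data*: $a$ as in the definition of $\Omega$, a number $h\in(1,2)$, $B$-typical numbers $\lambda_1,\dots,\lambda_4$, $B^D$-typical numbers $p_1,\dots,p_4$, and a $B^{2D}$-typical number $\xi$.

Write $Z=Z(\lambda,p,\xi)$, and complete $\lambda$ to the covector $(1,\lambda_1,\dots,\lambda_5)$ with $\lambda\cdot Z=0$. Since $0\le\lambda_ip_i-\sigma(\lambda_i,p_i)\le1/B$, we have $-3/2<\lambda_5<0$.

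Follow the staircase with $X_1,X_3,X_2,X_4$, and make two stops.

- At $b=P_5$, use (G2) to set $v=(1,\sqrt{1-\lambda_1},\dots,\sqrt{1-\lambda_5},a_3^{18})$.
- At $b=P_*/2$, use (G3) to run the trajectory of Proposition 4(1).

Next insert the following arcs, each with its own duration.

- Each generator of type (a), (b) or (c), at the point of the staircase on its line $\mathbb RP$.
- Each generator of type (d), at $P_{2+\lambda_i}$ or at $a_3P'_{2+\lambda_i}$, according to its family.
- Each generator in (G2), (G3) and (G5), at the corner $(0,1,0,0)$.
- The field $-X_*$, at the initial point. We call its duration $\mu$.

Let $\theta$ be the vector of these durations. The endpoint $g(\theta)\in\Omega$ is polynomial in $\theta$. For durations in $[0,2]$, the cost is bounded by a number $L$ independent of the data and of $\eta,\eta',K$. We fix this $L$.

These controls have defect zero. Indeed, each penalty vanishes when its generator is used. Among the inserted arcs only those of type (b) move $(w,v)$, and all penalties met from then on depend on $b$ alone. So the cost is $\tau+2\mu$, and
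$$\zeta(g(\theta))=hZ,\qquad\mathcal J(g(\theta))=\eta'hf(\xi)-K\mu a_1^k.\tag{6}$$

Apply Lemma 5(3) with $\delta\to0$, noting that $\bar z=\zeta$ here. We get
$$\partial_j\zeta\equiv\eta\sum_{i=1}^5\chi_{ij}\theta_{ij}(\partial_{z_i}-\lambda_i\partial_{z_0})\pmod{\mathbb R\zeta}.\tag{7}$$
Here $\theta_{ij}$ is the difference of the durations of the two generators (d) with indices $i,j$. The factors $\chi_{ij}$ are bounded above and below by positive constants.

Let $M(g)$ be the $5\times5$ matrix with columns $\zeta,\partial_1\zeta,\dots,\partial_4\zeta$, with row $0$ deleted. Define an open box $\Theta$ as follows. The four generators (d) with $i=j$ and sign $+$ have durations in $(1,2)$. All other durations lie in $(0,\theta_0)$. If $\theta_0\le2^{-k-1}$ is small enough, (7) gives
$$|\det M(g(\theta))|\gtrsim\eta^4\qquad(\theta\in\Theta),\tag{8}$$
uniformly in the data.

On $\Omega'=\{g\in\Omega:\det M\ne0,\ \zeta_5\ne0\}$ there is a unique covector $\lambda(g)$ with $\lambda_0=1$ that annihilates $\zeta$ and all $\partial_j\zeta$. It is smooth in $g$. By (7), $\lambda(g(\theta))=\lambda$ for $\theta\in\Theta$.

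### 5.2. Optimality

**Proposition 6.** *One can choose $\eta,\eta',K$ so that, for all data and all $\theta\in\Theta$, the trajectory above is a minimizer. Consequently, at $g=g(\theta)$,*
$$d(g)=\tau(g)+\frac{2\big(\eta'\zeta_5(g)f(\xi)-\mathcal J(g)\big)}{Ka_1(g)^k}.\tag{9}$$

*Proof.* Let $u$ be any control reaching $g$ with cost at most $\tau+2\mu$, and put $\delta=\mathrm{def}(u)$. We claim that
$$|F_1|\le C_2\delta,\qquad|F_2-hf(\xi)|\le C_3\delta,\tag{10}$$
where $C_2$ is independent of $\eta,\eta',K$, and $C_3$ is independent of $\eta',K$. Since $F_1,F_2$ are bounded, it suffices to treat small $\delta$. The case of defect zero follows by applying the argument with arbitrarily small $\delta>0$.

The first bound is in Lemma 5(2). For the second, Lemma 5(4) and (8) give $\lambda'=\lambda+O(\delta^{1/2})$. By Proposition 4(2),
$$\bar z=\bar z_5Z(\lambda,p',\xi')+O(\delta^2),\qquad\bar z_*=\bar z_5f(\xi')+O(\delta^2).$$
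Lemma 5(1) gives $\bar z_5=h+O(\delta)$ and $p'=p+O(\delta)$. It also gives $\lambda\cdot(\bar z-\zeta)=O(\delta^{3/2})$. Since $\lambda\cdot Z=0$, the last estimate reads
$$\xi'-\xi=\sum_{i=1}^4\big(\sigma(\lambda_i,p_i')-\sigma(\lambda_i,p_i)-\lambda_i(p_i'-p_i)\big)+O(\delta^{3/2}).$$
By Lemma 3(1), $\xi'-\xi=O(\delta^\gamma)$. By Lemma 3(2), $f(\xi')-f(\xi)=O(\delta)$. Together with Lemma 5(2), this proves (10).

Choose $\eta\le1/(2C_2)$, then $\eta'\le1/(2C_3)$, and then $K\ge2C_1$. Put $\mu'=\int u_{X_*}^-$. Then
$$|u|=\tau+2\big(\mathrm{neg}(u)+\mu'\big),$$
so $\mathrm{neg}(u)+\mu'\le\mu\le2^{-k-1}$. Also $|b_1|\le a_1+\mathrm{neg}(u)$, and $k$ is even. From (2), (3) and (10) we get
$$\mathcal J(g)\ge\eta'hf(\xi)-C_1\mathrm{neg}(u)-K\mu'a_1^k\big(1+2^k\mathrm{neg}(u)\big).$$
Comparison with (6) yields
$$\mu\le\mu'+\mathrm{neg}(u)\Big(\frac{C_1}{Ka_1^k}+2^k\mu'\Big)\le\mu'+\mathrm{neg}(u).$$
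Hence $|u|\ge\tau+2\mu$. Formula (9) follows from (6). ∎

### 5.3. The set of endpoints

It remains to show that the points $g(\theta)$ fill a set of positive measure. The *translate of $\psi$ at $P$* is the polynomial $\alpha\mapsto\psi(P+\alpha)$.

**Lemma 7.** *Let $1\le r\le k$, and let $\rho$ range over $\mathcal R$.*

1. *The span of the translates at the points $P_\rho$ of the forms of degree $r$ divisible by $b_1$ contains all polynomials of degree less than $r$. The same holds for $a_3P'_\rho$ and $b_4$.*
2. *Let $r\ge3$. Consider the translates at $P$ of those $\psi\in I_r$ with $d\psi(P)=0$, for $P=P_\rho$ and $P=a_3P'_\rho$. Their span contains all monomials of degree $2,\dots,r-1$, and all monomials of $I_r$, in the variables $\alpha$.*

*Proof.* First work in the variables $b_1,b_2$, and put $y=1+\alpha_2$. Since $|\mathcal R|>r$, we may extract coefficients of powers of $\rho$.

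The translates of $b_1^ib_2^{r-i}$ give $\alpha_1^ey^{r-i}$ for all $e\le i$. So forms of degree $r$ give all polynomials of degree at most $r$. Those divisible by $b_1$ give all polynomials of degree less than $r$. Multiplying by monomials in $b_3,b_4$ proves the first assertion of (1). The second follows from the symmetry $b_i\leftrightarrow b_{5-i}$ and scaling.

For $i+j=r-1$, the translate of $(b_1-\rho b_2)b_1^ib_2^j$ is $(\rho+\alpha_1)^{i+1}y^j-\rho(\rho+\alpha_1)^iy^{j+1}$. Its coefficients are
$$\alpha_1^e\Big(\tbinom{i+1}ey^j-\tbinom iey^{j+1}\Big),\qquad0\le e\le i+1 .$$
For $e\ge1$, descending induction on $j$ gives all $\alpha_1^ey^j$ with $e+j\le r$. For $e=0$ we get $\alpha_2y^j$ with $j<r$. So the forms vanishing at $P_\rho$ give all polynomials of degree at most $r$ vanishing at $0$.

For (2), take $\psi=b_4\psi_1(b_3,b_4)\psi_2(b_1,b_2)$, where $\psi_1$ is a monomial, $\deg\psi_2\ge1$, and $\psi_2(P_\rho)=0$ if $\psi_1=1$. By the above, we obtain all the required monomials divisible by $\alpha_4$. By symmetry we obtain those divisible by $\alpha_1$.

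For $j\ge1$ and $2\le i+j<r$, the translate of $b_3^j(b_2-b_1/\rho)^ib_1^{r-i-j}$ is a nonzero multiple of $\alpha_2^i\alpha_3^j$, modulo monomials divisible by $\alpha_1\alpha_3$. Symmetry gives the remaining monomials $\alpha_2^i$. ∎

**Proposition 8.** *The map $\Pi=(a_1,a_3,a_4,\zeta,\lambda_1,\dots,\lambda_4):\Omega'\to\mathbb R^{13}$ is a submersion. For all data, $g(\Theta)$ contains a nonempty relatively open subset of the corresponding fibre of $\Pi$.*

*Proof.* Let $\mathfrak g_0\subset\mathfrak g$ consist of the elements with no $b$-component. Let $\mathfrak s\subset\mathfrak g_0$ be the image of the right-trivialized differential of $\theta\mapsto g(\theta)$ at $\theta=0$. It is spanned by the inserted generators, each pulled back by the flow up to its insertion time. We show that $\mathfrak s$ has codimension at most $10$ in $\mathfrak g_0$.

A pull-back changes a homogeneous field only by terms of lower degree. Every generator outside (G1) is inserted, so $\mathfrak g_0\subset\mathfrak s+\mathfrak a'$. It therefore suffices to bound the codimension of $\mathfrak s\cap\mathfrak a'$ in $\mathfrak a'$.

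Split $\mathfrak a'=\mathfrak h\oplus\mathfrak z\oplus\mathfrak c$ into graded subspaces:

- $\mathfrak h$ consists of the fields vanishing on $\{w=0,v=0\}$;
- $\mathfrak z$ is spanned by the fields $\psi(b)\partial_J$ and $\psi(b)\partial_{z_i}$, for $0\le i\le5$;
- $\mathfrak c$ is spanned by the remaining fields $\psi(b)\partial_y$.

Put $\alpha=b-o$. Subtracting the two signs in (G4), we see that $\mathfrak s$ contains the pull-back of each $Y$.

Up to the insertions of type (a), the flow is a translation of $b$. Lemma 7(1) gives $\mathfrak h\subset\mathfrak s$.

A field $\psi(b)\partial_J$ pulls back to its translate. Type (c) and Lemma 7(2) give the monomials of degree $2,\dots,k-1$ and those of $I_k$, times $\partial_J$. The translates of $b_1^{k-1}b_j$ for $j=3,4$, and of $b_4^{k-1}b_j$ for $j=1,2$, then give the linear monomials. The two insertions of $X_*$ give $((a_1+\alpha_1)^k-\alpha_1^k)\partial_J$, hence $\partial_J$. So $\mathfrak s$ contains every element of $\mathfrak a'$ that has only a $J$-component.

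At $\theta=0$, only the $J$-components of the generators used depend on $z$. Thus $\psi(b)\partial_{z_i}$ pulls back to its translate, modulo fields already in $\mathfrak s$. Type (c) gives the monomials of degree $2,\dots,k_1-1$ and those of $I_{k_1}$, times each $\partial_{z_i}$. Type (d) then gives all $\alpha_j(\partial_{z_i}-\lambda_i\partial_{z_0})$. Hence $\mathfrak s\cap\mathfrak z$ has codimension at most $6+4$ in $\mathfrak z$.

After the insertions of type (b), the flow is that of $X_4$, whose coefficients depend on $b$ alone. By Lemma 7(1), $\mathfrak s$ contains the pull-back of $\mathfrak c$ by the entire flow. Since pull-back is unipotent with respect to the grading, this space is still a complement of $\mathfrak h\oplus\mathfrak z$. The bound on the codimension follows.

The algebra $\mathfrak g$ is graded and contains all $\alpha_2\alpha_j\partial_{z_i}$, where $\alpha_2=b_2-1$. Taking homogeneous components, it contains $\psi\partial_{z_i}$ for every affine $\psi(b)$. Right multiplication by the exponentials of these fields adds an arbitrary affine function of $\alpha$ to $\zeta(g,\alpha)$. So $(\zeta,\partial_1\zeta,\dots,\partial_4\zeta)$ is a submersion for fixed $a$.

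For fixed $M$, the deleted row determines $(\lambda_1,\dots,\lambda_5)$ by a linear isomorphism. Also $\zeta_0=-\sum_{i\ge1}\lambda_i\zeta_i$ with $\zeta_5\ne0$. Thus $\Pi$ is a submersion, and its fibres have dimension $\dim\mathfrak g_0-10$.

The polynomial map $\theta\mapsto g(\theta)$ has at least this rank at $0$, hence also at some point of $\Theta$. Since $g(\Theta)$ lies in one fibre, the proposition follows. ∎

## 6. Euclidean non-rectifiability of spheres

*Proof of Theorem 1.* For $g\in\Omega'$ put $p_i=\zeta_i/\zeta_5$ and, where it is defined,
$$\xi(g)=\frac{\zeta_0}{\zeta_5}+\sum_{i=1}^4\sigma(\lambda_i(g),p_i).$$
Let $\mathcal G\subset\Omega'$ be the Borel set on which $\xi(g)\in(0,1)$ and (9) holds with $\xi=\xi(g)$.

By Fubini's theorem, the data of Section 5.1 correspond to a subset of positive measure of $\mathbb R^{13}$. By Propositions 6 and 8, each fibre of $\Pi$ over this subset contains a nonempty relatively open set of points of $\mathcal G$. So $\mathcal G$ has positive measure in $\Omega$. Its radial projection $\Sigma\subset S$ therefore has $\mathfrak m(\Sigma)>0$.

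Let $E\subset S$ be Borel with $\mathcal H^{n-1+\varepsilon}(E)=0$. We claim that $\mathfrak m(E\cap\Sigma)=0$. The map $(g,r)\mapsto\mathrm{dil}_{1/r}g$ is a diffeomorphism from $\Omega\times(0,\infty)$ onto an open subset of $G$. Under it, $S$ corresponds to the graph of $d$. Let $E'$ be the preimage of $E$.

Cover $\Omega'$ by countably many charts $(x,y)\in\mathbb R\times\mathbb R^{n-2}$ in which $x=\zeta_0/\zeta_5$ and $y$ includes $\lambda_i,p_i$ for $1\le i\le4$. By Eilenberg's inequality [Fe, 2.10.25], the slice of $E'$ at almost every $y$ is $\mathcal H^{1+\varepsilon}$-null.

On such a slice, $\xi$ is a translate of $x$. Formula (9) has the form $d=H_0(x)+H_1(x)f(\xi)$, with $H_0,H_1$ smooth and $H_1\ne0$. So a diffeomorphism of the slice carries the graph of $d|_{\mathcal G}$ into the graph of $f$. Lemma 3(3) and Fubini's theorem prove the claim.

Now take the direct power $G^j$, with the union of the generating sets of the factors. It is the asymptotic cone of the corresponding power of the lattice, and its distance from the identity is $\sum d(g_i)$. In polar coordinates, the radial projections of the factors of a uniform point of its unit ball are independent, with law $\mathfrak m$. Hence the part of the sphere where some factor projects into $\Sigma$ has cone measure
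$$1-(1-\mathfrak m(\Sigma))^j .$$
The slicing argument applies to this part, with $n=\dim G^j$. One includes the other factors among the coordinates $y$, so that their distances are constant on each slice. Taking $j$ large completes the proof. ∎

*Proof of Theorem 2.* Let $G$ now be the group of Theorem 1. Let $F$ be the set of points other than the identity at which one of the three assertions fails. It is dilation-invariant. We show that the graph of $d$ over $F$ has $\sigma$-finite $\mathcal H^n$-measure.

The set where $d$ is approximately differentiable is a countable union of sets on which $d$ is Lipschitz [Fe, 3.1.8].

If some minimizer to $g$ is not abnormal, the implicit function theorem gives an integer $j$ such that $d(g')\le d(g)+j|g'-g|$ whenever $|g'-g|<1/j$. For fixed $j$, the function $d$ is Lipschitz on every set of such points of diameter less than $1/j$.

Finally, let $d_j(g)$ be the infimum of the costs of concatenations of $j$ arcs with constant control that reach $g$. This function is semialgebraic on its domain, so its graph has dimension at most $n$. If the third assertion fails at $g$, then $d(g)=d_j(g)$ for some $j$.

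The diffeomorphism $(g,r)\mapsto(\mathrm{dil}_{1/r}g,r)$ takes the graph of $d|_F$ to $(F\cap S)\times(0,\infty)$. This set is thus $\mathcal H^{n+\varepsilon}$-null. By Eilenberg's inequality, $\mathcal H^{n-1+\varepsilon}(F\cap S)=0$. Theorem 1, applied to a Borel null set containing $F\cap S$, concludes the proof. ∎

## References

[Ba] Z. M. Balogh, *Size of characteristic sets and functions with prescribed gradient*, J. Reine Angew. Math. 564 (2003).

[BBLS] D. Barilari, U. Boscain, E. Le Donne, M. Sigalotti, *Sub-Finsler structures from the time-optimal control viewpoint for some nilpotent distributions*, arXiv:1506.04339.

[BL] E. Breuillard, E. Le Donne, *On the rate of convergence to the asymptotic cone for nilpotent groups and subFinsler geometry*, Proc. Natl. Acad. Sci. USA 110 (2013); arXiv:1204.1613.

[Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[KS] B. Kirchheim, F. Serra Cassano, *Rectifiability and parameterization of intrinsic regular surfaces in the Heisenberg group*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004).

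[Ku] I. Kupka, *Counterexample to the Morse–Sard theorem in the case of infinite-dimensional manifolds*, Proc. Amer. Math. Soc. 16 (1965).

[LN] E. Le Donne, L. Nalon, *Euclidean rectifiability of sub-Finsler spheres in free-Carnot groups of step 2*, arXiv:2403.10196.

[LNG] E. Le Donne, S. Nicolussi Golo, *Regularity properties of spheres in homogeneous groups*, Trans. Amer. Math. Soc. 370 (2018).

[LRT] A. Lerario, L. Rizzi, D. Tiberio, *A sub-Riemannian endpoint map with no regular values*, arXiv:2609.05991.

[LZ] L. V. Lokutsievskiy, M. I. Zelikin, *Finsler and sub-Finsler geodesics with chattering*, arXiv:2505.24474.

[MM] V. Magnani, J. Mirmina, *Unrectifiable surfaces with intrinsic regularity in Carnot groups*, arXiv:2610.15851.

[Pa] P. Pansu, *Croissance des boules et des géodésiques fermées dans les nilvariétés*, Ergodic Theory Dynam. Systems 3 (1983).

[Ra] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

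[Sa] E. Sawyer, *Families of plane curves having translates in a set of measure zero*, Mathematika 34 (1987).

[WZ] B. Wang, I. Zelenko, *An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps*, arXiv:2610.24080.
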